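\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{ass}{Assumption}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Hh}{\mathscr H}
\newcommand{\Ee}{\mathscr E}
\newcommand{\Qq}{\mathscr Q}
\newcommand{\Nn}{\mathscr N}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Vv}{\mathcal V}
\newcommand{\fq}{\mathfrak q}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\title{On the mode instability of Myers--Perry black holes}
\author{Claude}
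\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that mode stability fails for asymptotically flat vacuum black holes in higher dimensions. In every even dimension $D\ge6$, the massless wave equation has exponentially growing modes on a non-empty open set of subextremal Myers--Perry spacetimes. In every even dimension $D\ge 8$, we also obtain growing modes of the linearized Einstein equation which are not pure gauge. The modes are smooth at the future horizon and decay exponentially in space. They are discrete eigenvectors of a non-selfadjoint compact perturbation of a selfadjoint operator. The proofs combine a positive commutator argument, Pontryagin's invariant subspace theorem and the stability of characteristic values.
\end{abstract}

\tableofcontents

\section{Introduction}

A stationary black hole is mode stable if the linear field equations on it have no regular solution of the form $e^{-i\omega t}u$ with $\im\omega>0$. Whiting \cite{Wh} proved this for scalar, electromagnetic and gravitational perturbations of subextremal Kerr black holes. His theorem and its extension to real frequencies \cite{SR2} underlie the stability theory of the Kerr family, see \cite{Hi1} and the references given there. Scalar mode stability was recently proved for all subextremal Kerr--de Sitter black holes \cite{Hi2}. Growing scalar modes have been constructed on Kerr after adding a mass \cite{SR1} or a potential, or after giving up the vacuum equations \cite{Mo}.

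In higher dimensions, the Kerr metric is replaced by the Myers--Perry family \cite{MP,ER}, and two questions have remained open. The first is whether Whiting's theorem for the wave equation extends to this family. Numerical searches with one angular momentum found no growing mode \cite{CSY,MI}. Neither did searches in the gravitational sectors that reduce to a scalar equation \cite{KKZ,KLR}, in the asymptotically flat case. The second is to prove that some Myers--Perry black holes have growing gravitational modes. Emparan and Myers \cite{EM} predicted an instability at fast rotation, and there is strong numerical evidence for it \cite{DFMSE,SY}. On the analytic side, the canonical energy of \cite{HW} was shown in \cite{HI} to take negative values on certain extremal black holes, and \cite{PW} derives exponential growth from negative energy for a class of axisymmetric perturbations. These methods do not produce a mode. A growing mode was constructed in \cite{Co} for the black string, which is not asymptotically flat. We know of no earlier proof that an asymptotically flat vacuum black hole has a growing mode, for either equation.

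We obtain two results.

The first answers the question on the wave equation in the negative, in every even dimension $D\ge6$ (Theorem \ref{t:wave}). The black holes concerned are singled out by one explicit inequality. It holds when one angular momentum is non-zero and moderate, and all the others are large.

The second provides growing solutions of the linearized Einstein equation in every even dimension $D\ge8$, under the same inequality, when two of the large angular momenta are equal (Theorem \ref{t:grav}).

The strategy has a parallel in the work of Bourget, Sambou and Taarabt \cite{BST} on lattice Schr\"odinger operators. They study the discrete spectrum and the embedded eigenvalues of a non-selfadjoint compact perturbation together, using characteristic values for the former and positive commutators for the latter. Their aim is to show that there are few eigenvalues. We use the same pair of tools to force eigenvalues to exist. With two angular momenta, there are non-axisymmetric waves which are invariant under the rotational part of the horizon generator. For such waves the generator of the dynamics is a compact perturbation of a selfadjoint operator, and it preserves an energy with finitely many negative directions. Pontryagin's theorem then yields eigenvalues in the closed upper half-plane, and a commutator argument shows that none of them is real (Theorem \ref{t:count}).

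Several ideas are borrowed. That negative energy which cannot be radiated causes instability goes back to Friedman \cite{Fr}; see also \cite{GHIW}. Pontryagin spaces are a standard setting for Klein--Gordon equations \cite{Ge,LNT}. It was argued in \cite{CL,Di} that momentum along a rotating black brane or ring acts as a mass and triggers the instability of \cite{SR1}. This is the heuristic behind our examples, which resemble rotating branes \cite{EM}. Decoupled gravitational sectors for equal angular momenta were found in \cite{KLR,MS,OY}. We derive the one we need directly.

Section \ref{s:res} contains the model and the statements. Real eigenvalues are excluded in Section \ref{s:emb}, and the non-real ones are counted in Section \ref{s:disc}. Theorems \ref{t:wave} and \ref{t:grav} are proved in Sections \ref{s:wave} and \ref{s:grav}. Section \ref{s:ex} treats the examples.

\medskip
\noindent{\bf Notations:} We fix $n\ge2$ and $D=2n+2$. The unit sphere of $\R\times\C^n$ is $\Sp$, with points $\xi=(\xi_0,\dots,\xi_n)$ and round measure $d\xi$. We write $\C^+=\{\im\omega>0\}$. The product of two $1$-forms is the symmetric one, $\alpha\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$. The Morse index of a Hermitian form is the largest dimension of a subspace on which it is negative definite. The constants $c,C>0$ may change from line to line.

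\section{Model and Main results}\label{s:res}

\subsection{The model}

\paragraph{The background.} The parameters are $\pi=(r_+,a_1,\dots,a_n)\in(0,\infty)^{n+1}$, subject to
\begin{equation}\label{subext}
\sum_{i=1}^n\frac{2r_+^2}{r_+^2+a_i^2}>1 .
\end{equation}
We set
\[
\Pi(r)=\prod_{i=1}^n(r^2+a_i^2),\qquad 2M=\frac{\Pi(r_+)}{r_+},\qquad \Delta=\Pi-2Mr,\qquad \sigma=\frac{2Mr}{\Pi}.
\]
As $\Pi/r$ is strictly convex on $(0,\infty)$, condition \eqref{subext} says that $r_+$ is the largest root of $\Delta$ and is simple. In other words, the black hole is subextremal. The formulas
\[
z_0=r\xi_0,\qquad z_i=(r^2+a_i^2)^{1/2}\xi_i
\]
identify $(r_+,\infty)\times\Sp$ with the exterior $\Oo\subset\R\times\C^n$ of an ellipsoid. Put $\phi_i=\arg z_i$ and
\[
F=\xi_0^2+\sum_{i=1}^n\frac{r^2|\xi_i|^2}{r^2+a_i^2},\qquad G_r=r^2d\xi_0^2+\sum_{i=1}^n(r^2+a_i^2)|d\xi_i|^2 .
\]
The Euclidean metric of $\Oo$ is $F\,dr^2+G_r$, with volume form $dz=\Pi F\,dr\,d\xi$. The Myers--Perry metric on $\R\times\Oo$ is
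\begin{equation}\label{metric}
g=-dt^2+\frac{F\,dr^2}{1-\sigma}+G_r+\frac\sigma F\Big(dt-\sum_{i=1}^na_i|\xi_i|^2d\phi_i\Big)^2 .
\end{equation}
It is Ricci flat and asymptotically flat \cite{MP,ER}. Let $w_i(r)=a_i/(r^2+a_i^2)$. The angular velocities of the horizon are $\Omega_i=w_i(r_+)$. The metric extends analytically across the future horizon $r=r_+$ in the ingoing coordinates
\begin{equation}\label{ingoing}
t^*=t+\int\frac\Pi\Delta\,dr,\qquad \phi_i^*=\phi_i+\int\frac{\Pi w_i}\Delta\,dr .
\end{equation}

\paragraph{The reduced operator.} The last term of \eqref{metric} has rank one, and the $1$-form in it has square $-F$ for the sum of the other terms. The inversion and determinant formulas for rank-one perturbations show that the volume form of $g$ is $dt\,dz$, and that
\begin{equation}\label{box}
\Box_g=-\partial_t^2+\dv(A\nabla)-\Theta\Big(\partial_t+\sum_iw_i\partial_{\phi_i}\Big)^2,\qquad A=I-\sigma\,\nu\otimes\nu,\qquad \Theta=\frac{\sigma}{F(1-\sigma)} .
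\end{equation}
Here $\dv$ and $\nabla$ are Euclidean and $\nu=\nabla r/|\nabla r|$. For $m=(m_1,m_2)\in\mathbb Z^2$ we put $w=m_1w_1+m_2w_2$ and
\begin{equation}\label{P}
P_m(\omega)=-\dv(A\nabla)-\omega^2-\Theta(\omega-w)^2 .
\end{equation}
Let $\Hh=L^2(\Oo,(1+\Theta)dz)$. Let $\Ee$ and $\Qq$ be the completions of $C_c^\infty(\Oo)$ for the norms
\[
\|u\|_\Ee^2=\int_\Oo A\nabla u\cdot\nabla\bar u\,dz,\qquad \|u\|_\Qq^2=\|u\|_\Ee^2+\|u\|_\Hh^2 .
\]
Then $P_m(\omega)$ is bounded from $\Qq$ to its dual $\Qq^*$.

\paragraph{The sectors.} The \emph{scalar sector} $\mathcal S_m$ consists of the functions $e^{i(m_1\phi_1+m_2\phi_2)}U$, where $U$ does not depend on $\phi_1,\dots,\phi_n$. By \eqref{box}, for $u\in\mathcal S_m$,
\begin{equation}\label{red}
\Box_g(e^{-i\omega t}u)=-e^{-i\omega t}P_m(\omega)u .
\end{equation}
If $n\ge3$ and $a_2=a_3$, the group $U(2)$ acts isometrically on $(z_2,z_3)$. Put $\varrho^2=|z_2|^2+|z_3|^2$. For $m_2\ge4$, the \emph{tensor sector} $\mathcal T_m$ consists of the functions
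\[
e^{im_1\phi_1}(z_2/\varrho)^{m_2-2}\,U,
\]
where $U$ is $U(2)$-invariant and does not depend on $\phi_1,\dots,\phi_n$. Each sector is the range of a projection obtained by averaging over a compact symmetry group of \eqref{P}. So it reduces all the spaces and operators considered here.

\subsection{Growing modes}

\begin{de}\label{d:mode}
A growing mode of the wave equation is a non-zero solution $\psi=e^{-i\omega t}u(z)$ of $\Box_g\psi=0$, with $\omega\in\C^+$, which is smooth up to the future horizon in the coordinates \eqref{ingoing}, and such that $u$ and its derivatives decay exponentially as $r\to\infty$.

A growing mode of the linearized Einstein equation is a symmetric $2$-tensor $h=e^{-i\omega t}h_0$, with $\omega\in\C^+$ and $h_0$ stationary, which solves $D_g\Ric(h)=0$, has the same regularity and decay, and is not equal to $\mathcal L_Xg$ for any smooth vector field $X$ on $\R\times\Oo$.
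\end{de}

Let $p_i(r)=(r_+^2+a_i^2)/(r^2+a_i^2)$, so that $w_i=\Omega_ip_i$ and $\sigma=(r/r_+)\,p_1\cdots p_n$.

\begin{ass}\label{a:main}
There is $r>r_+$ at which
\begin{equation}\label{crit}
r\Big(\frac{p_1}{a_1}+\frac{p_2}{a_2}\Big)<\sqrt{\frac{\sigma}{1-\sigma}}\;|p_1-p_2| .
\end{equation}
\end{ass}

We denote by $\Uu$ the open set of parameters which satisfy \eqref{subext} and Assumption \ref{a:main}. For $n\ge3$, we put $\Uu'=\Uu\cap\{a_2=a_3\}$. These sets are not empty:

\begin{prop}\label{p:ex}
If $0<a_1\le r_+$ and $a_i\ge64\sqrt{n-1}\;r_+^4/a_1^3$ for all $i\ge2$, then $\pi\in\Uu$. Moreover, $(1,1,10)\in\Uu$ for $D=6$, and $(1,1,10,10)\in\Uu'$ for $D=8$.
\end{prop}

Our main results are the following.

\begin{theo}\label{t:wave}
Let $D\ge6$ be even.
\begin{itemize}
\item[(a)] If $\pi\in\Uu$ and $\Omega_1/\Omega_2$ is rational, the wave equation has infinitely many linearly independent growing modes.
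\item[(b)] For each $k\ge1$, it has at least $k$ linearly independent growing modes for all $\pi$ in an open and dense subset of $\Uu$.
\end{itemize}
\end{theo}

\begin{theo}\label{t:grav}
Let $D\ge8$ be even. Statements (a) and (b) of Theorem \ref{t:wave} hold for the linearized Einstein equation, with $\Uu'$ in place of $\Uu$.
\end{theo}

\begin{rem}
\begin{itemize}
\item[(a)] The two numerical examples in Proposition \ref{p:ex} have $\Omega_1/\Omega_2=101/20$, so part (a) of the theorems applies to them.
\item[(b)] The proof of Lemma \ref{l:neg} shows that \eqref{crit} has a geometric meaning. It provides a timelike covector which annihilates both $\partial_t$ and the horizon generator $\partial_t+\sum\Omega_i\partial_{\phi_i}$. Thus these two fields span a spacelike plane somewhere outside the black hole. This cannot happen on Kerr.
\item[(c)] The theorems say nothing about odd dimensions, singly spinning black holes, or gravitational perturbations for $D=6$. For $k=1$, part (b) leaves a nowhere dense set of parameters undecided. The gravitational modes lie in the fast rotation regime of \cite{EM}, but they are not the Gregory--Laflamme type modes predicted there.
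\end{itemize}
\end{rem}

\subsection{The number of non-real eigenvalues}

We call $m$ \emph{resonant} if $m_1\Omega_1+m_2\Omega_2=0$, that is, if $w(r_+)=0$. Set
\[
T=-\frac{\dv(A\nabla)}{1+\Theta},\qquad \beta=\frac{\Theta w}{1+\Theta},\qquad W=\frac{\Theta w^2}{1+\Theta},
\]
so that $P_m(\omega)=(1+\Theta)(T-W+2\omega\beta-\omega^2)$. For resonant $m$, we consider on $\Ee\oplus\Hh$ the operator
\begin{equation}\label{H}
H=H_0+V,\qquad H_0(u,v)=(v,Tu+2\beta v),\qquad V(u,v)=(0,-Wu),
\end{equation}
with domain $\{(u,v):v\in\Qq,\ Tu\in\Hh\}$. Its eigenvectors for an eigenvalue $\omega\ne0$ are the pairs $(u,\omega u)$ with $u\in\Qq\setminus\{0\}$ and $P_m(\omega)u=0$. We also define the form
\[
\fq_m(u)=\|u\|_\Ee^2-\int_\Oo\Theta w^2|u|^2dz,\qquad u\in\Ee .
\]

\begin{theo}\label{t:count}
Let $m$ be resonant, and restrict $H$ and $\fq_m$ to $\mathcal S_m$ or to $\mathcal T_m$. Then the Morse index $\kappa$ of $\fq_m$ is finite, and $H$ has exactly $\kappa$ eigenvalues in $\C^+$, counted with algebraic multiplicity.
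\end{theo}

\section{Absence of embedded eigenvalues}\label{s:emb}

Put $K=\Pi(\omega-w)$. Since $\Pi F\Theta=\Pi^2/\Delta-\Pi$, we have
\begin{equation}\label{radial}
\Pi F\,P_m(\omega)=-\partial_r\Delta\partial_r-\frac{K^2}\Delta+\Vv(r).
\end{equation}
Here $\Vv(r)$ is a second order elliptic operator on $\Sp$ with positive principal symbol. Its coefficients are smooth in $r$ across $r_+$, and it is symmetric in $L^2(\Sp)$ when $\omega$ is real. Near the horizon, $\|u\|_\Qq^2$ is equivalent to
\begin{equation}\label{Qnorm}
\iint\big(\Delta|\partial_ru|^2+|\nabla_\Sp u|^2+\Delta^{-1}|u|^2\big)\,dr\,d\xi .
\end{equation}

The next result uses the commutator with the radial derivative, which is positive because $\Delta'(r_+)>0$. The polynomial weights in its second step are those of Kato \cite{Ka}.

\begin{prop}\label{p:real}
If $\omega\in\R$, $u\in\Qq$ and $P_m(\omega)u=0$, then $u=0$.
\end{prop}

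\begin{proof}
By ellipticity, $u$ is real analytic in the connected set $\Oo$. It is therefore enough to show that $u$ vanishes near the horizon. We use the variable $s=-\int dr/\Delta$, which tends to $+\infty$ as $r\to r_+$. In this proof, primes are $s$-derivatives and norms are those of $L^2(\Sp)$.

Choose $C_0$ so that the form of $\Vv+C_0$ is at least $1$ and is equivalent to the squared $H^1(\Sp)$ norm, uniformly near $r_+$. Put $B=\Delta(\Vv+C_0)$, $b(u)=\langle Bu,u\rangle$ and $k_0=K(r_+)^2\ge0$. Then
\begin{equation}\label{ode}
u''+k_0u-Bu=eu,\qquad e=k_0-K^2-C_0\Delta=O(\Delta).
\end{equation}
We have $B'=-(\partial_r\Delta)B-\Delta^2\partial_r\Vv$ and $b(u)\ge\Delta\|u\|^2$. Hence, for large $s$,
\begin{equation}\label{pos}
-B'\ge2cB,\qquad \|eu\|\le\epsilon(s)\,b(u)^{1/2},
\end{equation}
where $\epsilon=C\Delta^{1/2}$ decays exponentially in $s$. By \eqref{Qnorm}, the functions $\|u\|^2$, $\|u'\|^2$ and $b(u)$ are integrable at $+\infty$.

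\emph{Step 1: exponential decay.} Let $E=\|u'\|^2+k_0\|u\|^2-b(u)$. By \eqref{ode}, \eqref{pos} and the bound $\|u'\|^2\le E+b(u)$, we have for $s\ge s_0$, with $s_0$ large,
\[
E'=-\langle B'u,u\rangle+2\re\langle eu,u'\rangle\ge2c\,b(u)-\epsilon\big(b(u)+\|u'\|^2\big)\ge c\,b(u)-\epsilon E .
\]
So $\widetilde E=E\exp\int_{s_0}^s\epsilon$ satisfies $\widetilde E'\ge c\,b(u)$. It is non-decreasing and integrable, hence it is non-positive and tends to $0$. This gives $\|u'\|^2\le b(u)$ and
\[
I(s):=\int_s^\infty b(u)\le-c^{-1}\widetilde E(s)\le C\,b(u(s))=-CI'(s).
\]
Therefore $I$ decays exponentially, and so does $\int_s^\infty\|u'\|^2$. It follows that $u(s)$ converges exponentially fast in $L^2(\Sp)$. The limit is $0$ since $\|u\|^2$ is integrable. In particular,
\begin{equation}\label{poly}
\int_{s_0}^\infty s^N\big(\|u\|^2+\|u'\|^2\big)\,ds<\infty\qquad\text{for all }N.
\end{equation}

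\emph{Step 2: vanishing.} For $j\ge0$, put $v=s^ju$ and
\[
E_j=\|v'\|^2+\Big(k_0+\frac{j(j+1)}{s^2}\Big)\|v\|^2-b(v).
\]
Equation \eqref{ode} becomes $v''-2js^{-1}v'+\big(k_0+j(j+1)s^{-2}\big)v-Bv=ev$. Hence
\begin{align*}
(s^2E_j)'&=(4j+2)s\|v'\|^2+2sk_0\|v\|^2-\langle(s^2B)'v,v\rangle+2s^2\re\langle ev,v'\rangle\\
&\ge2s\|v'\|^2+(2cs^2-2s)\,b(v)-2s^2\epsilon\,b(v)^{1/2}\|v'\| .
\end{align*}
This is non-negative for $s\ge s_1$, where $s_1$ does not depend on $j$. Suppose that $u(s_2)\ne0$ for some $s_2\ge s_1$. Then $E_j(s_2)>0$ for $j$ large, so $s^2E_j$ is bounded below by a positive constant on $[s_2,\infty)$. But $E_j\le C_js^{2j}(\|u\|^2+\|u'\|^2)$, which contradicts \eqref{poly}.
\end{proof}

\section{The discrete spectrum}\label{s:disc}

In this section $m$ is resonant, and all spaces are restricted to a fixed sector.

\subsection{Preliminaries}

\begin{lem}\label{l:comp}
The map $u\mapsto\Theta^{1/2}wu$ is compact from $\Ee$ to $L^2(\Oo,dz)$. The operator $H_0$ is selfadjoint in $\Ee\oplus\Hh$, and $V$ is compact.
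\end{lem}

\begin{proof}
Let $u\in C_c^\infty(\Oo)$. Hardy's inequality bounds $\int r^{-2}|u|^2dz$ over $\{r>r_++1\}$ by $C\|u\|_\Ee^2$. For $x=r-r_+\in(0,1)$ and $y\in(1,2)$, the Cauchy--Schwarz inequality gives
\[
|u(x,\xi)-u(y,\xi)|^2\le\log(2/x)\int_0^2x'\,|\partial_ru(x',\xi)|^2dx' .
\]
Together these yield
\begin{equation}\label{hardy}
\int_\Oo r^{-2}|u|^2dz\le C\|u\|_\Ee^2 .
\end{equation}
Since $m$ is resonant, $\Theta w^2=O(r-r_+)$ at the horizon. At infinity, $\Theta w^2=O(r^{-2n-3})$. So $r^2\Theta w^2$ tends to $0$ at both ends, and the first claim follows from \eqref{hardy} and Rellich's theorem. As $\|Wu\|_\Hh^2\le\sup w^2\int\Theta w^2|u|^2dz$, the operator $V$ is compact.

Realize $T$ in $\Hh$ as the Friedrichs extension, with form domain $\Qq$. It is injective by \eqref{hardy}, so $T^{1/2}$ extends to a unitary map from $\Ee$ onto $\Hh$. This map transforms $(u,v)\mapsto(v,Tu)$ into the selfadjoint operator $(u,v)\mapsto(T^{1/2}v,T^{1/2}u)$. The remaining term of $H_0$ is bounded and symmetric.
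\end{proof}

We recall Pontryagin's theorem \cite{Po}, see also \cite[Chapter IX]{Bo}.

\begin{theo}\label{t:pont}
Let $H$ be selfadjoint in a Pontryagin space with $\kappa$ negative squares. Its domain contains an invariant subspace of dimension $\kappa$ on which the spectrum of $H$ lies in $\overline{\C^+}$. The span of the root vectors for all eigenvalues in $\C^+$ is neutral, and so has dimension at most $\kappa$.
\end{theo}

\subsection{Proof of Theorem \ref{t:count}}

Equip $\Ee\oplus\Hh$ with the energy form
\[
[(u,v),(u',v')]=\fq_m(u,u')+\langle v,v'\rangle_\Hh .
\]
By Lemma \ref{l:comp}, its Gram operator differs from the identity by a compact selfadjoint operator. Hence $\kappa<\infty$, and the null space $\Nn\subset\Ee$ of $\fq_m$ is finite-dimensional. The quotient $\mathscr X=(\Ee\oplus\Hh)/(\Nn\oplus0)$ is a Pontryagin space with $\kappa$ negative squares.

On the domain of $H$,
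\[
[H(u,v),(u',v')]=\fq_m(v,u')+\fq_m(u,v')+2\langle\beta v,v'\rangle_\Hh ,
\]
so $H$ is symmetric for the energy form. If $u\in\Nn$, then $Tu=Wu\in\Hh$ and $H(u,0)=0$. Thus $H$ induces a densely defined symmetric operator $\widehat H$ in $\mathscr X$. Every $\omega$ with $|\im\omega|>\|V\|$ is in the resolvent set of $H$, and hence in that of $\widehat H$. So $\widehat H$ is selfadjoint. For $\omega\ne0$, the operator $H-\omega$ is invertible on $\Nn\oplus0$, so the root spaces of $H$ and $\widehat H$ at $\omega$ are isomorphic.

We claim that $\widehat H$ has no real eigenvalue. For $\omega\ne0$ this is Proposition \ref{p:real}. For $\omega=0$, suppose that $H(u,v)\in\Nn\oplus0$. Then $v\in\Nn\cap\Qq$, so $P_m(0)v=0$, and $v=0$ by Proposition \ref{p:real}. The second component now reads $(T-W)u=0$, which means $u\in\Nn$. So $(u,v)$ is zero in $\mathscr X$.

It follows that the spectrum of $\widehat H$ on the invariant subspace of Theorem \ref{t:pont} lies in $\C^+$. The total multiplicity in $\C^+$ is therefore at least $\kappa$. It is at most $\kappa$ by the same theorem. \qed

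\subsection{Stability of the characteristic values}

The next result lets us leave the resonant parameters. It is a case of the operator Rouch\'e theorem of \cite{GS}.

\begin{prop}\label{p:open}
Let $m$ be resonant for the parameter $\pi_0$, and let $\kappa\ge1$ in the given sector. For all $\pi$ close to $\pi_0$, with $a_2=a_3$ if the sector is $\mathcal T_m$, there are $\omega\in\C^+$ and a non-zero $u\in\Qq$ in this sector with $P_m(\omega)u=0$.
\end{prop}

\begin{proof}
At $\pi_0$ we have
\[
P_m(\omega)=(1+\Theta)(T-\omega^2)+2\omega\Theta w-\Theta w^2 .
\]
For $\omega\in\C^+$, the first term is invertible from $\Qq$ to $\Qq^*$. The other two are compact, because their quotients by $1+\Theta$ tend to $0$ at both ends. So $P_m$ is a holomorphic family of Fredholm operators of index $0$ on $\C^+$. By Theorem \ref{t:count}, the set of its characteristic values, the points where it is not invertible, is finite and non-empty. Choose a closed disc $\mathbb D\subset\C^+$ centred at one of them and containing no other.

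For varying $\pi$, identify $\Oo$ with $(0,\infty)\times\Sp$ through $x=r-r_+$. The space $\Qq$ and the sector are then independent of $\pi$, up to equivalence of norms. The functions $\Delta/x$, $\Pi$ and $F$ and the metric $G_r$ are comparable with their values at $\pi_0$, with constants that tend to $1$ as $\pi\to\pi_0$, uniformly in $(x,\xi)$. The function $w$ converges uniformly. Hence the form of $P_m(\omega)$ on $\Qq$ is norm continuous at $\pi_0$, uniformly for $\omega\in\mathbb D$.

For $\pi$ close to $\pi_0$, the family is thus Fredholm of index $0$ on $\mathbb D$, and has a uniformly bounded inverse on $\partial\mathbb D$. Suppose that it were invertible on all of $\mathbb D$ along a sequence $\pi\to\pi_0$. The maximum principle would bound the inverses at the centre of $\mathbb D$. Then the operator at $\pi_0$ would be invertible there, a contradiction.
\end{proof}

\section{Scalar perturbations}\label{s:wave}

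\subsection{Negative directions}

\begin{lem}\label{l:neg}
Let $\pi\in\Uu$, and let $m$ be resonant with $m_1<0<m_2$. For all large integers $j$, the form $\fq_{jm}$ takes negative values on $\mathcal S_{jm}$. If $\pi\in\Uu'$, it also takes negative values on $\mathcal T_{jm}$.
\end{lem}

\begin{proof}
We have $m=\lambda(-1/\Omega_1,1/\Omega_2)$ for some $\lambda>0$. Hence
\[
w=\lambda(p_2-p_1),\qquad \frac{|m_i|}{r^2+a_i^2}=\frac{\lambda p_i}{a_i}\quad(i=1,2).
\]
Take $r$ as in \eqref{crit}. Consider a point of this ellipsoid where $|\xi_i|^2=|m_i|/(|m_1|+|m_2|)$ for $i=1,2$, so that the other components of $\xi$ vanish. At this point,
\[
F\Big(\frac{m_1^2}{|z_1|^2}+\frac{m_2^2}{|z_2|^2}\Big)=r^2\Big(\frac{|m_1|}{r^2+a_1^2}+\frac{|m_2|}{r^2+a_2^2}\Big)^2<\frac\sigma{1-\sigma}\,w^2=F\Theta w^2 .
\]
So the function $Y=m_1^2|z_1|^{-2}+m_2^2|z_2|^{-2}-\Theta w^2$, which is the $g$-square of $m_1d\phi_1+m_2d\phi_2$, is negative there. Let $\theta\in C_c^\infty(\Oo)$ be real, non-zero, independent of the $\phi_i$ and supported in $\{Y<0\}$. The matrix $A$ is the identity on vectors tangent to the ellipsoids. Therefore
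\[
\fq_{jm}\big(\theta e^{ij(m_1\phi_1+m_2\phi_2)}\big)=\|\theta\|_\Ee^2+j^2\int_\Oo Y\theta^2dz ,
\]
which is negative for large $j$.

In the tensor case, let $Y'$ be $Y$ with $\varrho$ in place of $|z_2|$. It is $U(2)$-invariant and equals $Y$ at the chosen point. Take $\theta$ as before, $U(2)$-invariant and supported in $\{Y'<0\}$. The function $(z_2/\varrho)^{q-2}$ is a spherical harmonic on $S^3$ with eigenvalue $q(q-2)\le q^2$. With $q=jm_2$, we get
\[
\fq_{jm}\big(\theta e^{ijm_1\phi_1}(z_2/\varrho)^{q-2}\big)\le\|\theta\|_\Ee^2+j^2\int_\Oo Y'\theta^2dz ,
\]
and we conclude in the same way.
\end{proof}

\subsection{Regularity and decay}

In the next lemma, $m$ need not be resonant.

\begin{lem}\label{l:reg}
Let $\omega\in\C^+$, $u\in\Qq$ and $P_m(\omega)u=0$. Then $u$ and its derivatives decay exponentially at infinity, and $\exp\big(i\int K\Delta^{-1}dr\big)u$ is smooth on $[r_+,\infty)\times\Sp$.
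\end{lem}

\begin{proof}
Outside a large ball, $P_m(\omega)$ is a small perturbation of the Euclidean operator $-\dv\nabla-\omega^2$, and $\omega^2\notin[0,\infty)$. The energy estimate with a small exponential weight, followed by interior elliptic estimates, gives the decay.

Since $\im K(r_+)>0$, there is $\vartheta\in(-\frac\pi2,\frac\pi2)$ with $\re\big(-e^{i\vartheta}K(r_+)^2\big)>0$. For functions supported near the horizon, the real part of $e^{i\vartheta}$ times the form of \eqref{radial} therefore controls \eqref{Qnorm}, up to a multiple of the $L^2(dr\,d\xi)$ norm squared. Rotations of $\Sp$ commute with the first two terms of \eqref{radial}. Taking difference quotients along rotations, we find by induction that \eqref{Qnorm} is finite near $r_+$ for every angular derivative of $u$. With $x=r-r_+$, this says that $u$ and $x\partial_xu$ belong to $L^2(dx/x;H^k(\Sp))$ near $x=0$, for every $k$.

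Let $\gamma=-iK(r_+)/\partial_r\Delta(r_+)$, so that $\re\gamma>0$. The equation takes the form
\[
(x\partial_x)^2u-\gamma^2u=x\big(c_1(x)\,x\partial_xu+\widetilde\Vv(x)u\big),
\]
where the function $c_1$ and the angular operator $\widetilde\Vv$ are smooth up to $x=0$. We solve it by variation of constants and iterate. Each step gains one power of $x$ and loses two angular derivatives. The homogeneous solution $x^{-\gamma}$ is excluded by square integrability. No logarithm appears, since $\gamma+l\ne\pm\gamma$ for integers $l\ge1$. We obtain an expansion $u\sim x^\gamma\sum_{l\ge0}x^lu_l$ with $u_l\in C^\infty(\Sp)$, which can be differentiated thanks to the equation. So $x^{-\gamma}u$ is smooth up to $x=0$. Finally, $\exp\big(i\int K\Delta^{-1}dr\big)$ is $x^{-\gamma}$ times a smooth function.
\end{proof}

\subsection{Proof of Theorem \ref{t:wave}}

Let $u\in\Qq\cap\mathcal S_m$ be a non-zero solution of $P_m(\omega)u=0$ with $\omega\in\C^+$. By \eqref{red}, $\psi=e^{-i\omega t}u$ solves the wave equation. If $\xi^*$ denotes the point of $\Sp$ with the angles $\phi_i^*$, then
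\begin{equation}\label{phase}
\psi=e^{-i\omega t^*}\exp\Big(i\int\frac K\Delta\,dr\Big)\,u(r,\xi^*).
\end{equation}
By Lemma \ref{l:reg}, $\psi$ is a growing mode.

If $\Omega_1/\Omega_2$ is rational, there is a resonant $m$ with $m_1<0<m_2$. By Lemma \ref{l:neg} and Theorem \ref{t:count}, the sector $\mathcal S_{jm}$ contains such a solution for every large $j$. Modes in different sectors are linearly independent. This proves (a).

On $\Uu$ we have $a_1\ne a_2$. So the ratio
\[
\frac{\Omega_1}{\Omega_2}=\frac{a_1(r_+^2+a_2^2)}{a_2(r_+^2+a_1^2)}
\]
is strictly monotone in $r_+$ when the $a_i$ are fixed. The parameters with rational ratio are thus dense in $\Uu$, and also in $\Uu'$. Applying Proposition \ref{p:open} to $k$ of the sectors $\mathcal S_{jm}$, we find a neighbourhood of each of these parameters on which there are $k$ independent growing modes. This proves (b). \qed

\section{Gravitational perturbations}\label{s:grav}

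In this section $n\ge3$ and $a_2=a_3$.

\subsection{A decoupled equation}

On the set $z_2\ne0$, put
\[
\zeta=\frac{z_3}{z_2},\qquad \eta=\frac{\bar\zeta}{1+|\zeta|^2},\qquad e^{i\chi}=\frac{z_2}\varrho .
\]
These complex functions have independent differentials, and we use them as local coordinates along the orbits of $U(2)$. This is legitimate because $g$ is real analytic. We have
\[
\frac{|z_2|^2d\phi_2+|z_3|^2d\phi_3}{\varrho^2}=d\chi-i\eta\,d\zeta,\qquad \frac{|d\zeta|^2}{(1+|\zeta|^2)^2}=d\zeta\,d\eta+\eta^2d\zeta^2 .
\]
The round metric of $S^3$ is the square of the first expression plus the second. Let $x^A$ consist of $\chi$ and of local $U(2)$-invariant coordinates. Let $J$ be the complex Killing field $-i\partial_\chi=-i(\partial_{\phi_2}+\partial_{\phi_3})$. Then \eqref{metric} takes the form
\begin{equation}\label{kundt}
g=\gamma_{AB}\,(dx^A+\eta J^Ad\zeta)(dx^B+\eta J^Bd\zeta)+\varrho^2\,(d\zeta\,d\eta+\eta^2d\zeta^2),
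\end{equation}
where $\gamma_{AB}$ and $\varrho$ do not depend on $\chi$, $\zeta$, $\eta$. The ansatz below is a complex version of the travelling wave ansatz of \cite{GV}.

\begin{prop}\label{p:kundt}
If $\partial_\eta\Phi=0$, then
\[
D_g\Ric\big(\varrho^2\Phi\,d\zeta^2\big)=-\tfrac12\varrho^2\big(\Box_g\Phi+4\varrho^{-2}J\Phi\big)\,d\zeta^2 .
\]
\end{prop}

\begin{proof}
Here $\nabla$ and $\dv$ refer to $g$, which we use to identify vectors with $1$-forms. The dot is the bilinear product defined by $g$. Put $\ell=d\zeta$ and $f=\log\varrho$. By \eqref{kundt}, $\ell$ is the null vector $2\varrho^{-2}\partial_\eta$, and
\[
\mathcal L_{\partial_\eta}g=2J\,d\zeta+2\eta\varrho^2d\zeta^2 .
\]
Since $\ell$ is closed, $2\nabla\ell=\mathcal L_\ell g$. This gives
\begin{equation}\label{tau}
\nabla_a\ell_b=\ell_a\tau_b+\tau_a\ell_b,\qquad \tau=\varrho^{-2}J+\eta\,\ell-df .
\end{equation}
The fields $J$, $\ell$ and $df$ are mutually orthogonal. So $\tau\cdot\ell=0$, $\dv\ell=0$ and $\nabla_\ell\ell=0$. From \eqref{kundt} we also read
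\[
\mathcal L_\ell\tau=\mu\,\ell,\qquad \mu=2\varrho^{-2}+2\varrho^{-4}J\cdot J .
\]
For any $1$-form $\alpha$ with $\alpha\cdot\ell=0$, \eqref{tau} implies
\begin{equation}\label{lie}
\nabla_\alpha\ell=(\alpha\cdot\tau)\ell,\qquad \nabla_\ell\alpha=\mathcal L_\ell\alpha-(\alpha\cdot\tau)\ell .
\end{equation}
As $g$ is Ricci flat, we get $0=\nabla^c\nabla_a\ell_c=(\dv\tau+\mu)\ell_a$. On the other hand, $\dv\tau=2\varrho^{-2}-\Box_gf$. Hence
\begin{equation}\label{boxf}
\Box_gf=2\varrho^{-2}+\mu .
\end{equation}

Let $h=\varphi\,\ell\otimes\ell$ with $\ell\cdot d\varphi=0$, and put $\alpha=d\varphi+2\varphi\tau$. Then $\alpha\cdot\ell=0$ and $\mathcal L_\ell\alpha=2\mu\varphi\ell$. The tensor $h$ is trace free, so
\begin{align*}
2D_g\Ric(h)_{ab}&=\nabla^c\big(\nabla_ah_{bc}+\nabla_bh_{ac}-\nabla_ch_{ab}\big)\\
&=\nabla^c\big(\alpha_a\ell_b\ell_c+\alpha_b\ell_a\ell_c-\ell_a\ell_b\nabla_c\varphi\big)\\
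&=-\big(\Box_g\varphi+4\tau\cdot d\varphi+4(\tau\cdot\tau-\mu)\varphi\big)\ell_a\ell_b ,
\end{align*}
by \eqref{tau} and \eqref{lie}. We now take $\varphi=\varrho^2\Phi$ and use
\[
\tau\cdot d\Phi=\varrho^{-2}J\Phi-df\cdot d\Phi,\qquad \tau\cdot df=-df\cdot df,\qquad \tau\cdot\tau=\varrho^{-4}J\cdot J+df\cdot df .
\]
The last bracket becomes
\[
\varrho^2\Big(\Box_g\Phi+4\varrho^{-2}J\Phi+\big(2\Box_gf+4\varrho^{-4}J\cdot J-4\mu\big)\Phi\Big).
\]
The coefficient of $\Phi$ vanishes by \eqref{boxf} and the definition of $\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{t:grav}}

Let $u\in\Qq\cap\mathcal T_m$ be a non-zero solution of $P_m(\omega)u=0$ with $\omega\in\C^+$, and write $q=m_2\ge4$. We show that
\begin{equation}\label{h}
h=e^{-i\omega t}\,z_2^{-2}\,u\,(z_2\,dz_3-z_3\,dz_2)^2
\end{equation}
is a growing mode of the linearized Einstein equation.

\emph{The equation.} We have $h=\varrho^2\Phi\,d\zeta^2$, where $\Phi=e^{-i\omega t}(z_2/\varrho)^2u$. This function is $e^{iq\chi}$ times a $U(2)$-invariant function. So $\partial_\eta\Phi=0$ and $J\Phi=q\Phi$, and the field $\sum w_i\partial_{\phi_i}$ acts on $\Phi$ as multiplication by $iw$. In $\dv(A\nabla)$, the derivatives along the orbits of $U(2)$ enter only through $\varrho^{-2}$ times the Laplacian of $S^3$. That Laplacian acts as $-q(q+2)$ on $\Phi$ and as $-q(q-2)$ on $u$. Since $-q(q+2)+4q=-q(q-2)$, formula \eqref{box} gives
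\[
\Box_g\Phi+4\varrho^{-2}J\Phi=-e^{-i\omega t}(z_2/\varrho)^2P_m(\omega)u=0 .
\]
By Proposition \ref{p:kundt}, $D_g\Ric(h)=0$ on the dense set $z_2\ne0$.

\emph{Regularity.} The Taylor expansion in $(z_2,z_3)$ of a smooth element of $\mathcal T_m$ contains only the terms $z_2^{q-2}\varrho^{2l}$. So $u=z_2^{q-2}U$, where $U$ is smooth and $U(2)$-invariant, and $U$ inherits the conclusions of Lemma \ref{l:reg}. Hence
\[
h=e^{-i\omega t}\,U\,z_2^{q-4}(z_2\,dz_3-z_3\,dz_2)^2
\]
is smooth, solves the equation everywhere, and decays exponentially with its derivatives. If $z_2$ and $z_3$ are multiplied by a common function, then $z_2\,dz_3-z_3\,dz_2$ is multiplied by its square. Under the change of coordinates \eqref{ingoing}, $h$ therefore acquires exactly the factor in \eqref{phase}. So it is smooth up to the future horizon.

\emph{The mode is not pure gauge.} The $U(2)$-orbit of $h$ spans an irreducible representation $\mathcal W$. A basis is obtained by replacing $z_2^{q-4}$ with $z_2^{q-4-l}z_3^l$, for $0\le l\le q-4$. The circle $z_3\mapsto e^{i\vartheta}z_3$ acts on $\mathcal W$ with the weights $2,\dots,q-2$.

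Suppose that $h=\mathcal L_Xg$. The map $X\mapsto\mathcal L_Xg$ commutes with $U(2)$, so we may project $X$ on the isotypic component of $\mathcal W$. This component is spanned by the images of the equivariant maps from $\mathcal W$ to vector fields. The circle above fixes every point with $z_3=0$, and acts on the complexified tangent space there with the weights $0,\pm1$. So all vector fields in the component vanish on $\{z_3=0\}$. This set meets every orbit of $U(2)$, hence they vanish everywhere. Thus $h=0$, a contradiction.

We can now repeat the last two paragraphs of the proof of Theorem \ref{t:wave}, with $\mathcal T_{jm}$ and $\Uu'$ in place of $\mathcal S_{jm}$ and $\Uu$. This proves (a) and (b). \qed

\begin{rem}
The tensors \eqref{h} for different $j$, and their complex conjugates, belong to different representations of $U(2)$. So the modes are independent modulo gauge, and their real parts are not pure gauge either.
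\end{rem}

\section{Examples}\label{s:ex}

We prove Proposition \ref{p:ex}. By scaling, we may take $r_+=1$. Condition \eqref{subext} holds as soon as $a_1\le1$, because its first term is then at least $1$.

Let $a=a_1\le1$ and $b=\min_{i\ge2}a_i\ge64\sqrt{n-1}\,a^{-3}$. We choose $r=4/a^2\ge4$ and put $d=rp_1$. Then
\[
\frac1r\le d\le\frac2r,\qquad p_1\le\frac18,\qquad 1-\frac{r^2}{b^2}\le p_i\le1\quad(i\ge2),\qquad (n-1)\frac{r^2}{b^2}\le\frac1{256}.
\]
It follows that $\sigma\ge\frac{255}{256}d$ and $p_2-p_1\ge\frac{223}{256}$. So the right-hand side of \eqref{crit} exceeds $0.86\sqrt d$. Its left-hand side is at most
\[
\frac da+\frac rb\le\sqrt d\,\Big(\frac{\sqrt{2/r}}a+\frac{r^{3/2}}b\Big)\le\sqrt d\,\Big(\frac1{\sqrt2}+\frac18\Big)<0.84\sqrt d .
\]
This proves the first statement.

For $a_1=1$ and $a_2=10$, we choose $r=3/2$. Then $p_1=8/13$ and $p_2=404/409$. The left-hand side of \eqref{crit} is less than $1.08$, and $p_2-p_1>0.37$. For $D=6$ we have $\sigma=\frac32p_1p_2>0.9$. For $D=8$ and $a_3=10$ we have $\sigma=\frac32p_1p_2^2>0.9$. In both cases the right-hand side exceeds $3\times0.37=1.11$. \qed

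\end{document}
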